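\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\sfR}{\mathsf{R}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\per}{per}
\renewcommand{\paragraph}[1]{\medskip\noindent{\bf #1.}}

\title{Kadison--Singer for hypergraphs and sums of norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each term in a sum of seminorms on $\R^n$ has a leverage score, given by a mixed volume, and these scores add up to $n$. We show that if every score is at most $\delta$, then the terms can be divided into two groups whose sums agree up to relative error $O(\sqrt{\delta})$. The bound is optimal and does not depend on the dimension. It is an analog for arbitrary norms of the theorem of Marcus, Spielman, and Srivastava (2015). For a hypergraph of rank $D$ whose hyperedges have weighted effective resistance at most $\delta$, we obtain error $O(\sqrt{\delta\log D})$ for cuts and $O((\delta D^2\log D)^{1/4})$ for the spectral energy. It follows that all of these systems can be partitioned into unweighted sparsifiers.
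\end{abstract}

\tableofcontents

\section{Introduction}

Let $H=(V,E,w)$ be a weighted hypergraph on $n$ vertices whose hyperedges have size at most $D$. Repeated hyperedges are allowed. For $x\in\R^V$, put $r_e(x):=\max_{i,j\in e}|x_i-x_j|$ and
\[
C_H(x):=\sum_{e\in E}w_e\,r_e(x),\qquad Q_H(x):=\sum_{e\in E}w_e\,r_e(x)^2 .
\]
At the indicator of a set, both functions give the weight of the corresponding cut. The first is a sum of seminorms and the second is the spectral energy of $H$. An \emph{$\e$-sparsifier} for such a sum is a reweighted subsum that stays within a factor $1\pm\e$ of it everywhere.

For graphs, there are three successively stronger results. Sampling by effective resistances gives sparsifiers with $O(\e^{-2}n\log n)$ edges \cite{SS11}. A careful choice of weights gives $O(\e^{-2}n)$ edges \cite{BSS12}. Finally, Marcus, Spielman, and Srivastava \cite{MSS15} solved the Kadison--Singer problem in Weaver's form \cite{Wea04}: if $\sum_k a_ka_k^*=I$ and $\|a_k\|^2\le\delta$ for all $k$, then there are signs $\xi_k$ with
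\begin{equation}\label{eq:mss}
\Big\|\sum_k\xi_k\,a_ka_k^*\Big\|\lesssim\sqrt{\delta}.
\end{equation}
Thus a graph with small effective resistances can be \emph{partitioned} into sparsifiers. No edge is discarded, no weight is adjusted individually, and the hypothesis does not involve $n$.

For hypergraphs, after the work of \cite{KKTY21}, Lee \cite{Lee23} and Jambulapati, Liu, and Sidford \cite{JLS23} used chaining to sparsify $Q_H$ with $O(\e^{-2}n\log n\log D)$ hyperedges. Liu and Zhang \cite{LZ26} removed the factor $\log D$, matching the bound for cuts in \cite{CKN20}. Sums of arbitrary seminorms have sparsifiers of size $\e^{-2}n\,\mathrm{polylog}(n/\e)$ \cite{JLLS23}. Linear size was recently reached for $\ell_1$ by Reis and Rothvoss \cite{RR26} and for binary codes in \cite{BKMT26}. See also \cite{EW26} for equal-weight discretization in $L_p$, and \cite{BST19} for unweighted hypergraph sparsifiers with additive error. To our knowledge, no analog of \eqref{eq:mss} was known for general norms, or for $Q_H$ when $D\ge3$. We prove both.

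\smallskip

Let $N_1,\dots,N_m$ be seminorms on $\R^n$ whose sum $N$ is a norm. Write
\[
K_k:=\{y:\langle y,x\rangle\le N_k(x)\ \ \forall x\},\qquad K:=K_1+\dots+K_m,
\]
so that $K$ is the dual unit ball of $N$. The leverage score of a quadratic form is a logarithmic derivative of a determinant. By analogy, define the \emph{leverage score} of $N_k$ as
\begin{equation}\label{eq:tau}
\tau_k:=\frac{d}{dt}\Big|_{t=0^+}\log\vol(K+tK_k).
\end{equation}
These numbers are nonnegative and $\sum_k\tau_k=n$. For the cut function of a graph, $\tau_e$ is exactly $w_e$ times the effective resistance of $e$; see \eqref{eq:tree}.

\begin{theorem}\label{thm:norms}
If $\tau_k\le\delta$ for every $k$, then there is $\xi\in\{-1,1\}^m$ such that
\[
\Big|\sum_{k=1}^m\xi_kN_k(x)\Big|\le 24\sqrt{\delta}\,N(x),\qquad\forall x\in\R^n .
\]
\end{theorem}

For hypergraphs we can use the quantities that govern sampling in \cite{KKTY21,Lee23}. Distribute each weight $w_e$ among the pairs inside $e$, in any way that produces a connected weighted graph $G$ on $V$. Let $\sfR_{ij}$ be the effective resistance in $G$, and put $\sfR_{\max}(e):=\max_{i,j\in e}\sfR_{ij}$. When $H$ is connected, this can be done so that $\sum_ew_e\sfR_{\max}(e)\le n-1$ \cite[\S3]{Lee23}.

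\begin{theorem}\label{thm:hyper}
Suppose that $w_e\sfR_{\max}(e)\le\delta$ for every $e\in E$.
\begin{enumerate}
\item[(a)] There are signs with $\big|\sum_e\xi_ew_er_e(x)\big|\lesssim\sqrt{\delta\log D}\;C_H(x)$ for all $x\in\R^V$.
\item[(b)] There are signs with $\big|\sum_e\xi_ew_er_e(x)^2\big|\lesssim(\delta D^2\log D)^{1/4}\,Q_H(x)$ for all $x\in\R^V$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:partition}
There is a constant $c>0$ with the following property. Let $\e\in(0,1)$, and let $r$ be a power of two that is at most
\[
\frac{c\,\e^2}{\delta},\qquad\frac{c\,\e^2}{\delta\log D},\qquad\text{or}\qquad\frac{c\,\e^4}{\delta D^2\log D}
\]
in the setting of Theorem~\ref{thm:norms}, Theorem~\ref{thm:hyper}(a), or Theorem~\ref{thm:hyper}(b), respectively. Then the terms can be partitioned into $r$ classes so that $r$ times the sum over any class is an $\e$-sparsifier.
\end{corollary}

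For example, if a group of linear maps permutes the seminorms transitively, then $\tau_k=n/m$, and the family breaks into unweighted sparsifiers of average size $O(n/\e^2)$. This covers the cut function of every edge-transitive hypergraph, with no dependence on its rank.

The rate $\sqrt\delta$ in Theorem~\ref{thm:norms} is optimal. In Theorem~\ref{thm:hyper}, a hypothesis of the form $\delta\lesssim1/\log D$ is necessary for error below $1/3$, so the logarithm in (a) cannot be dropped; see Section~\ref{sec:lower}. Part (b) is dimension-free, but we do not expect its exponent or its dependence on $D$ to be sharp. For $D=2$ it is quantitatively weaker than \eqref{eq:mss}. Our arguments do not provide an efficient algorithm.

\subsection{Random one-sided signings and polarization}

A general norm comes with no characteristic polynomial, so we do not use interlacing families. We first construct a distribution on $\sigma\in\{-1,1\}^m$ with two properties. Every point of its support satisfies the one-sided bound $\sum_k\sigma_kN_k\ge-O(\sqrt\delta)N$, and flipping any single coordinate changes the distribution by only $O(\sqrt\delta)$ in total variation.

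\paragraph{From one side to two}
Such a distribution yields a two-sided signing. This step adapts the recent solution of the Koml\'os problem through directional total variation, due to Guo, Fang, and Lu \cite{GFL26}, in the elementary form given by Karingula and Lovett \cite{KL26}. The splitting of a density into a maximum and a minimum, and the induction in Lemma~\ref{lem:ternary}, are their ideas. We apply them to two independent samples, a device reminiscent of \cite{Lie83}.

\paragraph{Dilation and erosion}
To build the distribution, start with the uniform density on $2\sqrt\delta\,K$. At step $k$, split it into two branches. In the branch $\sigma_k=1$ the support may grow by $K_k$, and in the branch $\sigma_k=-1$ it must shrink by $K_k$. Any branch that still carries mass at the end certifies the one-sided bound. A volume argument for Minkowski sums also underlies \cite{RR26}. There one needs control only on average over the terms, whereas a partition requires control of every term throughout the process.

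The main new ingredient is a way of performing step $k$, for an arbitrary convex set $K_k$, that conserves mass exactly and never increases the boundary of the density as measured by any other $K_j$. It is a long sequence of two-point rearrangements (polarizations). Its action on a half-space can be computed explicitly, and that is enough to locate the support.

\paragraph{Choosing the initial density}
The process can start from any density, in any dimension. For Theorem~\ref{thm:hyper}(a) we use a convolution power of the uniform measure on a graphic zonotope. For Theorem~\ref{thm:hyper}(b) we use a Gaussian measure weighted by a power of a determinant. This is a probabilistic relative of the barriers in \cite{BSS12,MSS15}. Weights of this kind have also appeared in recent work on matrix discrepancy.

\subsection{Notation}

We write $A\lesssim B$ if $A\le CB$ for a universal constant $C$. The Euclidean norm is $\|\cdot\|$, and $h_W(x):=\sup_{y\in W}\langle y,x\rangle$ is the support function of $W$. Densities are Borel functions defined at every point, and finite sets carry counting measure. The map $\pi_k$ negates the $k$th discrete coordinate of its argument.

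For a convex body $W\subseteq\R^n$ with outer unit normal $\nu$, and a compact convex set $L$, put
\[
\per(W,L):=\frac{d}{dt}\Big|_{t=0^+}\vol(W+tL)=\int_{\partial W}h_L(\nu).
\]
This is $n$ times a mixed volume \cite[Ch.~5]{Sch14}. It is Minkowski linear in $L$, continuous and $(n-1)$-homogeneous in $W$, and satisfies $\per(W,W)=n\vol(W)$. In particular $\tau_k=\per(K,K_k)/\vol(K)$, and the $\tau_k$ sum to $n$.

\section{Balancing support functions}

For an integrable $f\ge0$ and a finite set $A\subseteq\R^n$ containing $0$, define
\[
\omega_A(f):=\int\Big(f(y)-\min_{v\in A}f(y+v)\Big)\,dy .
\]
For a convex set $L\ni0$, let $\omega(f,L)$ be the supremum of $\omega_A(f)$ over finite sets $0\in A\subseteq L$. This is the mass that $f$ loses when it is eroded by $L$. All of our results come from the next theorem.

\begin{theorem}\label{thm:general}
Let $K_1,\dots,K_m\subseteq\R^n$ be compact, convex, and symmetric about the origin. Let $f$ be a probability density with finite first moment and barycenter $b$ that vanishes outside a set $W$. Suppose that $\omega(f,2K_k)\le\eta\le1/13$ for all $k$. Then there is $\xi\in\{-1,1\}^m$ such that
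\[
\Big|\sum_k\xi_kh_{K_k}(x)\Big|\le6\big(h_W(x)-\langle b,x\rangle\big)+12\,\eta\sum_kh_{K_k}(x),\qquad\forall x\in\R^n .
\]
\end{theorem}

We will repeatedly use the fact that sorting two numbers is an $\ell_1$ contraction:
\begin{equation}\label{eq:sort}
|\max(a,b)-\max(a',b')|+|\min(a,b)-\min(a',b')|\le|a-a'|+|b-b'| .
\end{equation}

\subsection{Signings from nearly invariant distributions}

\begin{lemma}\label{lem:ternary}
Let $\Omega$ be a $\sigma$-finite measure space and $q$ a probability density on pairs $(d,z)\in\{-1,0,1\}^m\times\Omega$. Let $\psi$ be a $q$-integrable function of $z$ with values in a finite-dimensional space. Put
\[
\rho_k:=\Pr_q(d_k\ne0),\qquad\Delta_k:=\tfrac12\|q-q\circ\pi_k\|_1,
\]
and suppose that $\Delta_k\le1/6$ and $\rho_k-\Delta_k\ge1/3$ for all $k$. Then there are $\xi\in\{-1,1\}^m$ and a probability density $q'$, vanishing wherever $q$ does, such that $\E_{q'}d=\xi/6$ and $\E_{q'}\psi=\E_q\psi$.
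\end{lemma}

\begin{proof}
We induct on $m$, for all $\Omega$ and $\psi$ at once. For $m=0$ take $q'=q$.

Write $d=(d',d_m)$ and $q_j(d',z):=q(d',j,z)$. Enlarge $\Omega$ by a label in $\{0,\max,\min\}$, and define a density $\hat q$ on $\{-1,0,1\}^{m-1}\times\Omega\times\{0,\max,\min\}$ whose three layers are
\[
q_0,\qquad\max(q_1,q_{-1}),\qquad\min(q_1,q_{-1}).
\]
The law of $(d',z)$ is the same under $q$ and $\hat q$. For $k<m$, the number $\Delta_k$ does not increase, by \eqref{eq:sort}. Since $\Delta_m=\|q_1-q_{-1}\|_1$, the labels $\max$ and $\min$ have probabilities $(\rho_m+\Delta_m)/2$ and $(\rho_m-\Delta_m)/2$.

Apply the induction hypothesis to $\hat q$, appending the indicators of these two labels to $\psi$. We obtain $\xi_1,\dots,\xi_{m-1}$ and a density $\hat q'$ under which the labels have the same probabilities as before.

Now sample from $\hat q'$ and replace the label by a value of $d_m$. The label $0$ becomes $0$. The label $\max$ becomes a sign $j$ at which $q_j(d',z)$ is largest. The label $\min$ becomes an independent random sign with mean $t\in[-1,1]$. The resulting density $q'$ vanishes wherever $q$ does, and
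\[
\E_{q'}d_m=a+t\,\frac{\rho_m-\Delta_m}{2},\qquad\text{where }|a|\le\frac{\rho_m+\Delta_m}{2}
\]
and $a$ does not depend on $t$. Choose $\xi_m\in\{-1,1\}$ with $\xi_ma\ge0$. The hypotheses give
\[
\Big|a-\frac{\xi_m}6\Big|\le\max\Big(\frac16,\ \frac{\rho_m+\Delta_m}{2}-\frac16\Big)\le\frac{\rho_m-\Delta_m}{2},
\]
so some choice of $t$ yields $\E_{q'}d_m=\xi_m/6$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $p$ be a probability density on pairs $(\sigma,y)\in\{-1,1\}^m\times\R^n$ with finite first moment. Suppose that $\frac12\|p-p\circ\pi_k\|_1\le1/13$ for all $k$. Then there are $\xi\in\{-1,1\}^m$ and probability densities $p_+,p_-$, vanishing wherever $p$ does, such that
\[
\E_{p_\pm}\sigma=\E_p\sigma\pm\xi/6,\qquad\E_{p_\pm}y=\E_py .
\]
\end{lemma}

\begin{proof}
Take independent samples $(\sigma,y)$ and $(\sigma',y')$ from $p$. Put $d:=(\sigma-\sigma')/2$ and $s:=(\sigma+\sigma')/2$, and let $q$ be the density of $(d,z)$, where $z:=(s,y,y')$.

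If $d_k=0$, negating it does nothing. Otherwise, negating $d_k$ while fixing $z$ flips both $\sigma_k$ and $\sigma'_k$. Hence $\Delta_k\le2/13<1/6$. Also $|\E_p\sigma_k|\le1/13$, so
\[
\rho_k=\tfrac12\big(1-(\E_p\sigma_k)^2\big)\ge\tfrac{84}{169},\qquad\rho_k-\Delta_k\ge\tfrac{58}{169}>\tfrac13 .
\]
Apply Lemma~\ref{lem:ternary} with $\psi(z)=z$. Let $p_+$ and $p_-$ be the densities of $(s+d,y)$ and $(s-d,y')$ under $q'$.
\end{proof}

\subsection{A conservative dilation and erosion}

Given a pair $(g^+,g^-)$ of nonnegative functions and $v\in\R^n$, \emph{polarization along $v$} produces the pair defined by
\[
\tilde g^+(y+v):=\max\{g^+(y+v),g^-(y)\},\qquad\tilde g^-(y):=\min\{g^+(y+v),g^-(y)\}.
\]
In other words, the mass $(g^-(y)-g^+(y+v))_+$ moves from the point $y$ of the minus layer to the point $y+v$ of the plus layer.

Fix a symmetric polytope $P$ and an integer $T\ge1$. Starting from $(f/2,f/2)$, perform rounds $\ell=1,\dots,T$. In round $\ell$, polarize along $(2\ell/T)u$ for each vertex $u$ of $P$ in turn. Call the result $(S^+f,S^-f)$. Let $A_P\subseteq2P$ consist of $0$ and all the vectors used.

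\begin{lemma}\label{lem:split}
Let $f,f'\ge0$ be integrable with finite first moments, and put $\alpha(f):=\|S^+f-S^-f\|_1$.
\begin{enumerate}
\item[(i)] $\int S^+f+\int S^-f=\int f$, and $\|S^+f-S^+f'\|_1+\|S^-f-S^-f'\|_1\le\|f-f'\|_1$.
\item[(ii)] $\omega_A(S^+f)+\omega_A(S^-f)\le\omega_A(f)$ for every finite set $A\ni0$.
\item[(iii)] $\alpha(f)\le\omega_{A_P}(f)$, and $\int y\,(S^+f+S^-f-f)(y)\,dy\in\alpha(f)P$.
\item[(iv)] If $f$ vanishes outside $\{y:\langle y,x\rangle\le a\}$, then $S^\pm f$ vanishes outside
\[
\big\{y:\langle y,x\rangle\le a+(\pm1+1/T)\,h_P(x)\big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each polarization conserves total mass and is an $L_1$ contraction by \eqref{eq:sort}. This gives (i).

For (ii), write $\mathcal Eg(y):=\min_{v\in A}g(y+v)$. This operator commutes with translations and satisfies
\[
\mathcal E\min(g,g')=\min(\mathcal Eg,\mathcal Eg'),\qquad\mathcal E\max(g,g')\ge\max(\mathcal Eg,\mathcal Eg').
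\]
Therefore a polarization cannot decrease $\int\mathcal Eg^++\int\mathcal Eg^-$. This quantity starts at $\int\mathcal Ef$, and mass is conserved, so (ii) follows.

For (iii), note that the plus layer only increases and the minus layer only decreases. Thus the total mass transferred is $\int(f/2-S^-f)=\alpha(f)/2$. Since the plus layer is always at least $f/2$,
\[
S^-f(y)\ge\tfrac12\min_{v\in A_P}f(y+v),
\]
and so $\alpha(f)\le\omega_{A_P}(f)$. All transferred mass moves by a vector in $2P$, which gives the second claim.

For (iv), suppose that $g^\pm$ vanishes outside $\{\langle y,x\rangle\le a\pm\gamma\}$. After polarization along $v$, the same is true with $\gamma$ replaced by
\[
\max\{\gamma,\ \langle v,x\rangle-\gamma\}.
\]
Put $h:=h_P(x)\ge0$ and start this recursion at $\gamma=0$. We claim that after round $\ell$,
\[
\ell h/T\le\gamma\le(\ell+1)h/T .
\]
This holds for $\ell=0$. Throughout round $\ell$ we have $\gamma\ge(\ell-1)h/T$ and $\langle v,x\rangle\le2\ell h/T$, which proves the upper bound. At a vertex that maximizes $\langle u,x\rangle$, the new value is $\max\{\gamma,2\ell h/T-\gamma\}\ge\ell h/T$, which proves the lower bound. Taking $\ell=T$ gives (iv).
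\end{proof}

The gradual increase of $v$ is what makes (iv) work. A polarization reflects $\gamma$ across the value $\langle v,x\rangle/2$, and small increments keep the overshoot small for every $x$ at once.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose first that each $K_k$ is a polytope, and fix $T$. Let $S_k^\pm$ be the operators above for $P=K_k$. For $\sigma\in\{-1,1\}^k$, define $f_\sigma:=S_k^{\sigma_k}\cdots S_1^{\sigma_1}f$. By Lemma~\ref{lem:split}(i), the function $p(\sigma,y):=f_\sigma(y)$ is a probability density on $\{-1,1\}^m\times\R^n$.

Using (iii) at step $k$, and then (ii) at each earlier step,
\[
\alpha_k:=\sum_{\sigma\in\{-1,1\}^{k-1}}\|S_k^+f_\sigma-S_k^-f_\sigma\|_1
\le\sum_{\sigma\in\{-1,1\}^{k-1}}\omega_{A_{K_k}}(f_\sigma)\le\omega_{A_{K_k}}(f)\le\eta .
\]
The later steps are contractions, so $\frac12\|p-p\circ\pi_k\|_1\le\alpha_k\le\eta$. In particular $\E_p\sigma_k\le\eta$. By (iii), we also have $\E_py-b\in\sum_k\alpha_kK_k$. Since the $K_k$ are symmetric,
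\begin{equation}\label{eq:mean}
\langle\E_py,x\rangle\ge\langle b,x\rangle-\eta\sum_kh_{K_k}(x).
\end{equation}
Finally, (iv) shows that whenever $p(\sigma,y)>0$,
\begin{equation}\label{eq:support}
\langle y,x\rangle\le h_W(x)+\sum_k(\sigma_k+1/T)\,h_{K_k}(x),\qquad\forall x\in\R^n.
\end{equation}

Let $\xi,p_+,p_-$ be given by Lemma~\ref{lem:two}. Average \eqref{eq:support} under each of $p_+$ and $p_-$, and use \eqref{eq:mean}. This yields
\[
\frac16\Big|\sum_k\xi_kh_{K_k}(x)\Big|\le h_W(x)-\langle b,x\rangle+(2\eta+1/T)\sum_kh_{K_k}(x).
\]

For general $K_k$, apply this bound to symmetric polytopes $K_k^{(T)}\subseteq K_k$ that converge to $K_k$ as $T\to\infty$. Some sign vector occurs for infinitely many $T$, and that vector satisfies the conclusion.
\end{proof}

\subsection{Estimating the erosion}

The first estimate is classical. We include a proof for completeness.

\begin{lemma}\label{lem:layer}
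Let $L\ni0$ be compact and convex.
\begin{enumerate}
\item[(i)] For a convex body $W$, we have $\omega(\mathbf 1_W,L)\le\per(W,L)$.
\item[(ii)] For a Lipschitz, log-concave probability density $f$, we have $\omega(f,L)\le\int h_L(-\nabla f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), it suffices to bound the volume of $\{y\in W:y+L\not\subseteq W\}$. By approximating $W$ from outside, we may assume it is a polytope. For each facet $\Phi$, with outer normal $\nu_\Phi$, choose $v_\Phi\in L$ such that $\langle v_\Phi,\nu_\Phi\rangle=h_L(\nu_\Phi)$.

Given a point $y$ in the set, let $t\in[0,1)$ be maximal with $y+tL\subseteq W$. Some facet inequality is then tight, so $y+tv_\Phi\in\Phi$ for some $\Phi$. Hence the set is covered by the prisms $\Phi-[0,1]v_\Phi$, whose volumes add up to $\per(W,L)$.

For (ii), apply (i) to the convex sets $\{f\ge t\}$, integrate over $t>0$, and use the coarea formula.
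\end{proof}

A union bound over the vertices of $L$ loses a factor equal to their number. The next lemma shows that convolution reduces the loss to a logarithm.

\begin{lemma}\label{lem:conv}
Let $Z$ be a convex body and $A$ a set of at most $M$ vectors, where $M\ge1$. Suppose that
\[
\vol\big(Z\setminus(Z-tv)\big)\le t\kappa\vol(Z),\qquad\forall v\in A,\ t>0 .
\]
Put $q:=\lceil\log_2(3M)\rceil$, and let $f$ be the density of $Y:=Y_1+\dots+Y_{4q}$, where the $Y_i$ are independent and uniform in $Z$. Then $\omega\big(f,\conv(A\cup\{0\})\big)\le64\kappa$.
\end{lemma}

\begin{proof}
Fix $v\in A$ and $t\ge1$. Let $B$ be the fraction of indices $i$ with $Y_i+tv\notin Z$. Then
\[
\Pr(B\ge1/4)\le\binom{4q}{q}(t\kappa)^q\le(16t\kappa)^q.
\]
Shifting the first variable in the convolution integral, and using exchangeability, gives
\[
\frac{f(Y+tv)}{f(Y)}\ge\Pr(Y_1+tv\in Z\mid Y)=1-\E[B\mid Y].
\]
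If this ratio is below $1/2$, then $\Pr(B\ge1/4\mid Y)\ge1/3$. So the ratio is below $1/2$ with probability at most $3(16t\kappa)^q$. When it is at least $1/2$, log-concavity of $f$ gives $f(Y+v)/f(Y)\ge2^{-1/t}\ge1-1/t$.

Let $X:=\max_{v\in A}\big(1-f(Y+v)/f(Y)\big)_+$. Taking $t=1/u$, we have shown that
\[
\Pr(X>u)\le3M(16\kappa/u)^q\le(32\kappa/u)^q,\qquad0<u\le1 .
\]
Since $q\ge2$, integration gives $\E X\le64\kappa$. A log-concave function attains its minimum over a polytope at a vertex, so $\omega\big(f,\conv(A\cup\{0\})\big)\le\E X$.
\end{proof}

\section{Partitions into sparsifiers}

We prove each theorem in a slightly more flexible form that can be iterated.

\subsection{Sums of norms}

\begin{proposition}\label{prop:norms}
Let $N_k=h_{K_k}$ be seminorms with sum $N$. Suppose that $W$ is a symmetric convex body with $h_W\le N$, and that $\per(W,K_k)\le\delta\vol(W)$ for all $k$. Then there are signs with $|\sum_k\xi_kN_k|\le24\sqrt\delta\,N$.
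\end{proposition}

\begin{proof}
We may assume $24\sqrt\delta<1$, since otherwise any signs will do. Let $f$ be the uniform density on $2\sqrt\delta\,W$. By Lemma~\ref{lem:layer}(i) and homogeneity,
\[
\omega(f,2K_k)\le\frac{2\delta}{2\sqrt\delta}=\sqrt\delta<\frac1{13}.
\]
Theorem~\ref{thm:general}, with $b=0$, gives the bound $12\sqrt\delta\,h_W+12\sqrt\delta\,N\le24\sqrt\delta\,N$.
\end{proof}

Taking $W=K$ proves Theorem~\ref{thm:norms}.

\subsection{Hypergraph cuts}

We work in the subspace of $\R^V$ orthogonal to the constants. Write $b_{ij}:=\chi_i-\chi_j$, where $(\chi_i)$ is the standard basis. For a connected graph $G$ with conductances $c_{ij}$, define the zonotope
\[
Z_G:=\sum_{\{i,j\}}c_{ij}[-b_{ij},b_{ij}],\qquad\text{so that}\quad h_{Z_G}(x)=\sum_{\{i,j\}}c_{ij}|x_i-x_j| .
\]
By the determinant formula for the volume of a zonotope \cite[\S5.3]{Sch14}, $\vol(Z_G)$ equals the weighted number of spanning trees of $G$, up to a factor depending only on $n$. By the matrix-tree theorem, adding conductance $t$ between $i$ and $j$ multiplies that number by $1+t\sfR_{ij}$. Therefore
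\begin{equation}\label{eq:tree}
\vol\big(Z_G+t[-b_{ij},b_{ij}]\big)=(1+t\sfR_{ij})\vol(Z_G).
\end{equation}

\begin{proposition}\label{prop:cuts}
Let $G$ be any connected graph on $V$ with $h_{Z_G}\le C_H$ and $w_e\sfR_{\max}(e)\le\delta$ for all $e$. Then there are signs with $|\sum_e\xi_ew_er_e|\lesssim\sqrt{\delta\log D}\;C_H$.
\end{proposition}

\begin{proof}
Let $K_e:=w_e\conv\{b_{ij}:i,j\in e\}$. This set is symmetric, has at most $D^2$ vertices, and has support function $w_er_e$. Put
\[
q:=\lceil\log_2(3D^2)\rceil,\qquad\theta:=\sqrt{512\,q\delta},\qquad Z:=\frac{\theta}{4q}Z_G .
\]
We prove the bound $12\theta\,C_H$, so we may assume $12\theta<1$.

Slicing along lines parallel to $b_{ij}$ and using \eqref{eq:tree},
\[
\vol\big(Z_G\setminus(Z_G-tb_{ij})\big)\le\vol\big(Z_G+[0,t]b_{ij}\big)-\vol(Z_G)=\tfrac t2\,\sfR_{ij}\vol(Z_G).
\]
So the hypothesis of Lemma~\ref{lem:conv} holds for $Z$ and the vertices of $2K_e$, with $M=D^2$ and $\kappa=4q\delta/\theta$. The density $f$ in that lemma does not depend on $e$. It is centered, vanishes outside $\theta Z_G$, and satisfies
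\[
\omega(f,2K_e)\le256\,q\delta/\theta=\theta/2<1/13 .
\]
Theorem~\ref{thm:general} now gives the bound $6\theta\,h_{Z_G}+6\theta\,C_H\le12\theta\,C_H$.
\end{proof}

If $G$ is obtained by distributing the weights $w_e$, then $h_{Z_G}\le C_H$, because $|x_i-x_j|\le r_e(x)$ for $i,j\in e$. This proves Theorem~\ref{thm:hyper}(a).

\subsection{Spectral energy}

A maximum of squares $\max_u\langle u,x\rangle^2$ is an $\ell_\infty$ norm of the vector $(\langle u,x\rangle^2)_u$. We therefore apply Theorem~\ref{thm:general} in a space with one coordinate for each $u$. The next lemma supplies the initial density.

\begin{lemma}\label{lem:det}
Let $U$ be a finite family of vectors in $\R^n$, and let $\theta>0$. For $s\in\R^U$, put $B(s):=\theta I+\sum_us_uuu^*$. Consider the probability density
\[
f(s)\propto e^{-\|s\|^2/2}\,\det(B(s))^3\,\mathbf 1_{\{B(s)\succ0\}},
\]
and write $\rho_u:=\langle u,B(s)^{-1}u\rangle$. Under $f$, for every $u\in U$ and $t\in\R$,
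\[
\E\rho_u\le\|u\|^2/\theta,\qquad\E s_u=3\,\E\rho_u,\qquad\E e^{t(s_u-\E s_u)}\le e^{t^2/2}.
\]
\end{lemma}

\begin{proof}
Write $R:=B(s)^{-1}$. Where $f>0$, we have $\partial_u\log f=3\rho_u-s_u$ and $\partial_uR=-Ruu^*R$.

Fix a unit vector $x$, and let $\varphi$ be either $1$ or $\langle u,Rx\rangle^2$. On the convex set $\{B(s)\succ0\}$, the function $f\varphi$ is a Gaussian times a polynomial divisible by $\det B(s)$. It therefore vanishes on the boundary, and integration by parts gives
\[
\E[s_u\varphi]=\E[\partial_u\varphi+3\rho_u\varphi].
\]
The choice $\varphi=1$ gives $\E s_u=3\,\E\rho_u$. For $\varphi=\langle u,Rx\rangle^2$ we have $\partial_u\varphi=-2\rho_u\varphi$, so
\[
\E\big[s_u\langle u,Rx\rangle^2\big]=\E\big[\rho_u\langle u,Rx\rangle^2\big]\ge0 .
\]
Now expand $R=R\,B(s)\,R$ to obtain
\[
\E\langle x,Rx\rangle=\theta\,\E\|Rx\|^2+\sum_u\E\big[s_u\langle u,Rx\rangle^2\big]\ge\theta\,\big(\E\langle x,Rx\rangle\big)^2 .
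\]
All of these expectations are finite. Hence $\E R\preceq I/\theta$, which is the first claim.

Finally, $f$ is a standard Gaussian density times a log-concave function, and so is every exponential tilt of $f$. By the Brascamp--Lieb inequality \cite{BL76}, each coordinate has variance at most $1$ under any such density. Thus $t\mapsto\log\E e^{ts_u}$ has second derivative at most $1$, which gives the last claim.
\end{proof}

\begin{proposition}\label{prop:squares}
Let $U_1,\dots,U_m\subseteq\R^n$ be nonempty sets of at most $M$ vectors each, all satisfying $\|u\|^2\le\delta$. Put $F_k(x):=\max_{u\in U_k}\langle u,x\rangle^2$ and $F:=\sum_kF_k$. If $\|x\|^2\le F(x)$ for all $x$, then there are signs with
\[
\Big|\sum_k\xi_kF_k\Big|\lesssim\big(\delta M\log(2M)\big)^{1/4}F .
\]
\end{proposition}

\begin{proof}
Put
\[
\theta:=\sqrt{\delta M},\qquad\Gamma:=\sqrt{2\ln(2M)}+6,\qquad\lambda:=\sqrt{\Gamma/\theta}.
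\]
We prove the bound $48\sqrt{\Gamma\theta}\,F$, so we may assume $48\sqrt{\Gamma\theta}<1$. In particular $\theta<1$.

Let $U$ be the disjoint union of the $U_k$. Let $K_k\subseteq\R^U$ be the $\ell_1$ unit ball on the coordinates in $U_k$. Draw $s$ as in Lemma~\ref{lem:det}, and let $f_\lambda$ be the density of $\lambda s$, with barycenter $b$ and support $W$. This density is Lipschitz and log-concave.

By Lemma~\ref{lem:det} and the usual bound on a maximum of subgaussian variables,
\begin{align*}
\E\max_{u\in U_k}|s_u-3\rho_u|
&\le\E\max_{u\in U_k}|s_u-\E s_u|+\max_{u\in U_k}\E s_u+3\sum_{u\in U_k}\E\rho_u\\
&\le\sqrt{2\ln(2M)}+6M\delta/\theta\ \le\ \Gamma .
\end{align*}
Lemma~\ref{lem:layer}(ii) then gives $\omega(f_\lambda,2K_k)\le2\Gamma/\lambda=2\sqrt{\Gamma\theta}<1/13$.

For $x\in\R^n$, define $\hat x\in\R^U$ by $\hat x_u:=-\langle u,x\rangle^2$. Then $h_{K_k}(\hat x)=F_k(x)$. Since $B(s)\succeq0$ on the support of $f$, we have $h_W(\hat x)\le\lambda\theta\|x\|^2\le\lambda\theta F(x)$. Moreover,
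\[
-\langle b,\hat x\rangle=\lambda\sum_u(\E s_u)\langle u,x\rangle^2\le\lambda\,\frac{3\delta}{\theta}\,MF(x)=3\lambda\theta F(x).
\]
Apply Theorem~\ref{thm:general} and evaluate its conclusion at $\hat x$. This gives
\[
\Big|\sum_k\xi_kF_k(x)\Big|\le24\lambda\theta F(x)+24\sqrt{\Gamma\theta}\,F(x)=48\sqrt{\Gamma\theta}\,F(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}(b)]
Let $L_G$ be the Laplacian of $G$, restricted to the subspace orthogonal to the constants. Put
\[
U_e:=\big\{\sqrt{w_e}\,L_G^{-1/2}b_{ij}:i,j\in e\big\}.
\]
Each $U_e$ has at most $D^2$ vectors, of squared length $w_e\sfR_{ij}\le\delta$. For $z=L_G^{1/2}x$ we have $F_e(z)=w_er_e(x)^2$. Since $(x_i-x_j)^2\le r_e(x)^2$ for $i,j\in e$,
\[
\|z\|^2=\langle x,L_Gx\rangle\le Q_H(x)=F(z).
\]
Now apply Proposition~\ref{prop:squares} with $M=D^2$.
\end{proof}

\subsection{Repeated halving}

\begin{proof}[Proof of Corollary~\ref{cor:partition}]
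In any of the three settings, let $F$ be the full sum and $F_I$ the sum over a set $I$ of terms. The relevant proposition gives relative error $\beta(\delta)=A\delta^\gamma$, where $\gamma\in\{1/2,1/4\}$ and $A$ does not depend on $\delta$.

If $F_I\ge F/t$, then the same proposition applies to $I$ with $t\delta$ in place of $\delta$. Indeed, in Proposition~\ref{prop:norms} replace $W$ by $W/t$. In Proposition~\ref{prop:cuts}, divide the conductances by $t$. In Proposition~\ref{prop:squares}, multiply the vectors by $\sqrt t$. So $I$ splits into two parts, each with sum between $(1-\beta(t\delta))F_I/2$ and $(1+\beta(t\delta))F_I/2$.

Write $r=2^J$, and split every class at each depth $j=0,\dots,J-1$, using $t=2^{j+1}$. If $c$ is small enough, then
\[
\sum_{j<J}\beta(2^{j+1}\delta)\le7\beta(r\delta)\le\e/4 .
\]
By induction, every class at depth $j$ satisfies $(1-\e/4)F\le2^jF_I\le e^{\e/4}F$. This justifies the choice of $t$ at the next depth, and $j=J$ gives the claim.
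\end{proof}

The corollary also has a consequence for seminorms with no hypothesis on the scores. Divide each nonzero $N_k$ into $\lceil\tau_km/n\rceil$ equal pieces. This produces at most $2m$ pieces, each of leverage at most $n/m$. If $m$ exceeds a large multiple of $n/\e^2$, take $r$ of order $\e^2m/n$. The smallest class is then a weighted $\e$-sparsifier with $O(n/\e^2)$ terms.

\subsection{Lower bounds}\label{sec:lower}

\paragraph{The rate $\sqrt\delta$}
For the cut function of the complete graph, $\tau_e=2/n$ by symmetry. We recall the standard argument, going back to \cite{ES72}, that every signing has relative error $\Omega(n^{-1/2})$.

Split the vertices into nearly equal parts $V_1$ and $V_2$. Choose $x_i\in\{-1,1\}$ at random on $V_1$. For $j\in V_2$, let $x_j\in\{-1,1\}$ agree in sign with $\sum_{i\in V_1}\xi_{ij}x_i$. By Khintchine's inequality, some outcome has
\[
\sum_{i\in V_1,\,j\in V_2}\xi_{ij}x_ix_j\gtrsim n^{3/2}.
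\]
Since $|x_i-x_j|=1-x_ix_j$, negating $x$ on $V_2$ changes $\sum\xi_{ij}|x_i-x_j|$ by twice this amount. One of the two vectors therefore has discrepancy $\Omega(n^{3/2})$, while $N(x)\le n^2$.

\paragraph{The dependence on the rank}
Fix $k\ge1$. Take a root $o$ and a vertex $v_S$ for each set $S\subseteq\{1,\dots,4k\}$ of size $2k$. Join each $v_S$ to $o$ by $k$ parallel edges, and add the hyperedges
\[
e_i:=\{o\}\cup\{v_S:i\in S\},\qquad i=1,\dots,4k.
\]
All weights are $1$. Then $D\le2^{4k}$ and all effective resistances are at most $2/k$, so we may take $\delta=2/k\le8/\log_2D$.

Under any signing, there is a set $S$ of $2k$ indices whose hyperedges have the same sign. The cut around $v_S$ has weight $3k$ and discrepancy at least $k$. So the relative error is at least $1/3$, for both $C_H$ and $Q_H$.

\end{document}
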